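# Partition function of the 2D Coulomb gas confined by a hard wall with corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** The free energy of a two-dimensional one-component plasma in a smooth container is predicted to include the universal term $\frac{\chi}{12}\log N$, with $\chi$ the Euler characteristic. We determine what becomes of this term when the wall has corners. For $\beta=2$ we obtain the large $N$ expansion, including the constant term, for every connected container with a piecewise smooth wall and every smooth positive neutralising background. No symmetry is assumed. A corner of exterior angle $\pi\alpha$ lowers the coefficient of $\log N$ by $\frac1{48}(\alpha+\alpha^{-1}-2)$, which is the Cardy–Peschel law for a free field living outside the container. For a square box the coefficient is $5/72$. The constant term is an explicit functional of Polyakov–Alvarez type, plus a universal function of each angle.

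## 1 Introduction

### 1.1 Confined plasmas and corner anomalies

The two-dimensional one-component plasma consists of $N$ unit charges with pair potential $-\log|z-w|$, moving in a container filled with a fixed neutralising background. For a disk at inverse temperature $\beta=2$ it was solved by Alastuey and Jancovici [2]. Jancovici, Manificat and Pisani [3] later argued that the free energy in any smooth container has the form
$$\beta F= AN+B\sqrt N+\frac{\chi}{12}\log N+\cdots. \tag{1.1}$$
Their reason was that the electric potential of a conductor behaves as a critical free field. Zabrodin and Wiegmann [5] related the constant term to the determinant of the Laplacian outside the region occupied by the particles.

Rigorous expansions to this order in the plane have relied on symmetry or on special structure. Radial potentials without a wall are treated in [6, 7]. Allard, Forrester, Lahiry and Shen [1] added a circular hard wall, confirmed (1.1) for disk and annulus droplets, and examined how universal the coefficient of $\log N$ is. See also [8] for the cylinder, [9] for quadratic fields with a point charge, and [10] for closed surfaces.

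In a critical system this coefficient also depends on corners. By Cardy and Peschel [4], for a free field in a domain of linear size $\mathsf L$, a corner of opening $\pi\alpha$ contributes $\frac1{24}(\alpha-\alpha^{-1})\log\mathsf L$ to the free energy. The smooth part of the boundary contributes $-\frac1{12\pi}\log \mathsf L$ times its total curvature. In the plasma the field is screened inside the container and fluctuates freely outside. Applying these rules to the exterior with $\mathsf L\sim\sqrt N$, one expects the last term in (1.1) to become
$$\Big(\frac\chi{12}-\frac{\Upsilon}{48}\Big)\log N,\qquad \Upsilon:=\sum_j\Big(\alpha_j+\frac1{\alpha_j}-2\Big), \tag{1.2}$$
where the $\pi\alpha_j$ are the *exterior* angles.

The closest earlier theorem is due to Johansson and Viklund [11]. They treat the $\beta=2$ gas in a Jordan domain with corners and *no* background, so that all particles collect on the wall. Starting from an exact formula in terms of the Grunsky operator, they find the coefficient of $\log N$. It has the same shape as $\Upsilon$, but involves the interior angles and has a different prefactor. With a background no such formula is available. To our knowledge the term (1.2) has not been established for any container with a corner, not even a square.

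We prove (1.2) for $\beta=2$, and obtain the constant term as well.

### 1.2 Description of the model

A *container* is a bounded connected open set $\Omega\subset\mathbb C$ whose boundary $\Gamma$ consists of $2-\chi$ disjoint Jordan curves. Each curve is a finite union of *sides*, which are regular $C^\infty$ arcs up to their endpoints. The sides meet at *vertices* $p_j$ with interior angles $\theta_j\in\,]0,2\pi[$, and $\alpha_j:=2-\theta_j/\pi$.

We orient $\Gamma$ with $\Omega$ on its left and write $n$ for the unit normal pointing into $\Omega$. The curvature measure $d\Theta$ is the differential of the tangent angle, including the atoms $\pi-\theta_j$. Its total mass is $2\pi\chi$.

Let $b$ be a smooth positive function on $\mathbb C$ such that $d\mu:=\pi^{-1}b\,\mathbf 1_\Omega\,dA$ is a probability measure, with $dA$ Lebesgue measure. The background charge is $-N\mu$. Put
$$Q(z):=2\int\log|z-w|\,d\mu(w),\qquad I[\mu]:=\iint\log|z-w|\,d\mu(z)\,d\mu(w).$$
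The partition function at $\beta=2$, including the self-energy of the background, is
$$Z_N(\Omega,b):=\frac{e^{N^2I[\mu]}}{N!}\int_{\Omega^N}\prod_{k<l}|z_k-z_l|^2\prod_k e^{-NQ(z_k)}\,dA(z_k). \tag{1.3}$$
Apart from the factor $e^{N^2I[\mu]}$, this is the normal matrix model with a hard wall placed at the boundary of its droplet. Constant $b$ gives the plasma of [2, 3].

## 2 Main results

Two universal constants from [1] appear. With $\Phi(x):=\log(\frac12\operatorname{erfc}x)$, they are
$$\gamma^{\rm in}:=-\frac1{\sqrt2}\int_{-\infty}^0\Phi(x)\,dx,\qquad \beta^{\rm in}:=-\int_{-\infty}^0\frac{x^2+1}{6}\,\Phi'(x)\,dx .$$

We also need some functionals of $(\Omega,b)$. Let $L$ equal $\log b$ on $\overline\Omega$ and be bounded and harmonic elsewhere. Put $E[\mu]:=\int L\,d\mu$. Let $\phi$ map each hole conformally onto the unit disk, and the unbounded component of $\mathbb C\setminus\overline\Omega$ onto $\{|w|>1\}$ with $\phi(\infty)=\infty$. Let $U_\delta$ be $\mathbb C\setminus\overline\Omega$ with the disks of centre $p_j$ and radius $\delta/\sqrt{b(p_j)}$ removed. Define
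$$\mathcal A_\delta:=\int_{U_\delta}\Big|\frac{\phi''}{\phi'}\Big|^2dA,\qquad \mathcal A:=\lim_{\delta\to0}\Big(\mathcal A_\delta-\pi\Upsilon\log\frac1\delta\Big),\qquad \mathcal B:=\frac1{2\pi}\oint_\Gamma\log|\phi'|\,d\arg\phi .$$
The limit exists by (A.2). If $\chi=1$, then $e^{-\mathcal B}$ is the logarithmic capacity of $\Omega$. Finally, with $\partial=\partial/\partial z$,
$$F[\Omega,b]:=\frac{\mathcal A}{24\pi}+\frac{\mathcal B}{6}-\frac1{24\pi}\Big(\int_\Omega|\partial L|^2dA+\oint_\Gamma L\,d\Theta\Big)+\frac1{8\pi}\int_{\mathbb C}|\partial L|^2dA. \tag{2.1}$$

### 2.1 General background

**Theorem 2.1.** *There is a locally Lipschitz function $\kappa$ on $]0,2\pi[$, with $\kappa(\pi)=0$, such that for every container $\Omega$ and every $b$ as above, as $N\to\infty$,*
$$\begin{aligned}\log Z_N={}&-\frac12N\log N+\frac N2\big(\log(2\pi^3)-E[\mu]\big)-\sqrt N\,\frac{\gamma^{\rm in}}{\pi}\oint_\Gamma\sqrt b\,ds-\Big(\frac\chi{12}-\frac\Upsilon{48}\Big)\log N\\&+F[\Omega,b]+\frac{\beta^{\rm in}-\frac1{16}}{2\pi}\int_\Omega\Delta L\,dA+\chi\Big(\zeta'(-1)+2\beta^{\rm in}-\frac{\log2}2\Big)+\sum_j\kappa(\theta_j)+{\rm o}(1).\end{aligned} \tag{2.2}$$

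The theorem holds for any choice of the maps $\phi$ in the holes, so $F$ does not depend on that choice.

### 2.2 Uniform background

Take $b$ constant. A dilation of the container by a factor $\lambda$ multiplies (1.3) by $\lambda^N$, so Theorem 2.1 gives the thermodynamic limit.

**Corollary 2.2.** *Dilate a fixed container so that it holds $N$ particles at fixed density $\rho_{\rm b}$, and let $|\Omega|$ and $|\Gamma|$ be the resulting area and perimeter. Then*
$$-\log Z_N=\frac{\rho_{\rm b}}2\log\Big(\frac{\rho_{\rm b}}{2\pi^2}\Big)|\Omega|+\gamma^{\rm in}\sqrt{\frac{\rho_{\rm b}}\pi}\,|\Gamma|+\Big(\frac\chi{12}-\frac1{48}\sum_j\frac{(\pi-\theta_j)^2}{\pi(2\pi-\theta_j)}\Big)\log N+{\rm const}+{\rm o}(1).$$

**Example 2.3.** For a regular $m$-gon the coefficient of $\log N$ in the free energy is $\frac{m+1}{12(m+2)}$. This is $\frac1{15}$ for the triangle and $\frac5{72}$ for the square, and it tends to the disk value $\frac1{12}$ as $m\to\infty$. All rectangles share the value $\frac5{72}$ and the constant $4\kappa(\pi/2)$, so the dependence on the aspect ratio is explicit up to ${\rm o}(1)$.

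### 2.3 Discussion

For a smooth wall, the Polyakov–Alvarez formula [12] identifies the first two terms of (2.1) with $-\frac12\log\det\Delta$ of the complement of $\Omega$, suitably normalised. Thus (2.2) has the structure anticipated in [5]. The logarithmic term is the scaling anomaly of the constant term: replacing $b$ by $Nb$ in (2.1) adds exactly $-(\frac\chi{12}-\frac\Upsilon{48})\log N$. Since $\Upsilon>0$ as soon as one angle differs from $\pi$, the coefficient in (1.1) detects corners. A sharp re-entrant corner can reverse its sign.

The proof deforms the container into a disk. We choose a deformation that preserves the background measure and the length element $\sqrt b\,ds$ of the wall. Its strain then vanishes on the wall, and this gains one order of accuracy. Only the *leading* behaviour near the wall and near the corners is needed to reach the constant term. That behaviour is obtained by compactness, without solving the wedge problem.

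Several ingredients come from elsewhere. Computing a corner term from the Schwarzian part of the stress tensor is the idea of [4]. Ward identities and transport for Coulomb gases are developed in [5, 13, 14]. Lemma 3.1(a), (b) is Hörmander's $L^2$ method [15]. Pairing a polynomial with a dual potential is familiar from the $\bar\partial$-problem for planar orthogonal polynomials [16]. Szegő-type asymptotics at a soft edge are in [17], and a Hilbert space approach to local limits at smooth hard edges is in [18].

We do not evaluate $\kappa$ in closed form; it is given by integrals over an infinite wedge. We do not treat cusps, $\beta\neq2$, or walls that compress the gas so as to carry a macroscopic charge.

## 3 Asymptotic expansion of the mean field and the stress

Put $h:=N^{-1/2}$ and $\varphi:=NQ$, so that $\partial\bar\partial\varphi=Nb\mathbf 1_\Omega$. We add constants to $\varphi$ when convenient. Let $d$ be the distance to $\Gamma$, and let $r$ be the minimum of $1$ and the distance to the vertices. Implicit constants are uniform over smooth compact families of pairs $(\Omega,b)$.

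Write $\|f\|_A^2:=\int_A|f|^2e^{-\varphi}dA$, and let $\langle\cdot,\cdot\rangle$ be the inner product for $A=\Omega$. Let $\mathcal P$ be the polynomials of degree less than $N$, and $P$ the orthogonal projection onto them. The Cauchy transform is $\mathcal Cg(w):=\pi^{-1}\int g(z)(w-z)^{-1}dA(z)$.

The basic object is the average, in the ensemble (1.3),
$$R(w,\zeta):=\mathbb E\prod_{k}\frac{w-z_k}{\zeta-z_k}.$$
From it we form the mean field and the stress,
$$J(\zeta):=(\partial_w-\partial\varphi(\zeta))R\big|_{w=\zeta},\qquad T(\zeta):=(\partial_w-\partial\varphi(\zeta))^2R\big|_{w=\zeta}-\partial^2\varphi(\zeta). \tag{3.1}$$
For $H$ holomorphic near $\zeta$, the *change of gauge* $\varphi\mapsto\varphi-2\operatorname{Re}H$, $R\mapsto e^{H(\zeta)-H(w)}R$ leaves $J$ and $T$ unchanged.

Set $C(w):=R(w,\zeta)/(w-\zeta)$. Then
$$C-(w-\zeta)^{-1}\in\mathcal P,\qquad \langle C,q\rangle=0\quad(q\in\mathcal P). \tag{3.2}$$
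To see the second relation, write $\langle C,q\rangle$ as an integral over $z_1,\dots,z_N,w$. The integrand is an antisymmetric function of these $N+1$ variables times the conjugate of $q(w)\prod_{k<l}(z_k-z_l)$. The latter has degree less than $N$ in each variable, so its antisymmetrisation vanishes.

We will show that away from the wall $J$ and $T$ approach
$$J_0:=\tfrac12\partial L,\qquad T_0:=\partial J_0+J_0^2+\tfrac16\Sigma,\qquad \Sigma:=\begin{cases}\partial^2L-\frac12(\partial L)^2&\text{in }\Omega,\\ \{\phi,z\}&\text{outside }\overline\Omega,\end{cases} \tag{3.3}$$
where $\{\phi,z\}$ is the Schwarzian derivative.

On each component $U$ of $\mathbb C\setminus\overline\Omega$ we have $e^\varphi=|\mathsf E|^2$, with $\mathsf E$ holomorphic and zero-free. In the unbounded component $|\mathsf E|\asymp|w|^N$ at infinity. Continue $\mathsf E$ into $\Omega$ along the integral curves of a smooth field transversal to all sides, by requiring $|\mathsf E|^2=e^\varphi$ and $d\arg\mathsf E=\frac12{*d\varphi}$ along each curve. Since $d(\frac12{*d\varphi})=2Nb\,dA$ in $\Omega$, Stokes' formula gives $\bar\partial\log\mathsf E={\rm O}(Nd)$. If we use instead the normals $w=z(s)+x\,n(s)$ of a side, it gives
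$$\bar\partial\log\mathsf E=nBx+{\rm O}(Nx^2),\qquad B:=Nb(z(s)). \tag{3.4}$$

**Lemma 3.1.** *Let $D$ be empty, or a disk of radius ${\rm O}(h)$ at distance ${\rm O}(h)$ from $\Gamma$. Let $u,G\in W^{1,2}_{\rm loc}(\mathbb C)$ be holomorphic off $\overline\Omega\cup\overline D$, with $u={\rm O}(w^{N-1})$ and $G={\rm O}(w^{-N-1})$ at infinity. Put $M:=\|u\|_\Omega+h\|\bar\partial u\|_{\mathbb C}$ and $M':=h\|e^\varphi\bar\partial G\|_{\mathbb C}$. Then:*

*(a) $\|e^\varphi G\|_\Omega\lesssim M'$.*

*(b) $\|u\|_\Omega\lesssim\|Pu\|_\Omega+h\|\bar\partial u\|_{\mathbb C}$.*

*(c) The norms of $ue^{-\varphi/2}$ and $Ge^{\varphi/2}$ in $L^4(\mathbb C\setminus\Omega)$ are ${\rm O}(h^{-1/2}M)$ and ${\rm O}(h^{-1/2}M')$ respectively. If $D$ is empty, then $|u|e^{-\varphi/2}\lesssim(hd)^{-1/2}M$ outside $\overline\Omega$.*

*Proof of Lemma 3.1.* Two integrations by parts over $\mathbb C$ give
$$\int|\bar\partial G|^2e^\varphi=\int|\partial G+G\partial\varphi|^2e^\varphi+\int(\partial\bar\partial\varphi)\,|G|^2e^\varphi,$$
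and (a) follows.

For (c), let $\eta$ equal $1$ on $U$ and vanish from depth $h$ in $\Omega$ onwards, with $|\nabla\eta|\lesssim h^{-1}$. The function $\eta u/\mathsf E$ vanishes at infinity, so it equals $\mathcal Cg$ with $g:=\bar\partial(\eta u/\mathsf E)$. Here $g$ is supported in a layer $d\lesssim h$, and $\|g\|_{L^2}\lesssim M/h$.

If $D$ is empty, $g$ is supported in $\overline\Omega$. The pointwise bound then follows from Cauchy–Schwarz, since the integral of $|z-w|^{-2}$ over that part of the layer is ${\rm O}(h/d(w))$.

For the $L^4$ bound we argue by duality. If $f=\mathcal Cf_1$, then $\|f\|_{L^4}+\|\nabla f\|_{L^{4/3}}\lesssim\|f_1\|_{L^{4/3}}$. The layer is foliated by uniformly Lipschitz curves, and on each of them $\int|f|^2ds\lesssim\|f\|_{L^4}\|\nabla f\|_{L^{4/3}}+\|f\|_{L^4}^2$. Hence $\mathcal C$ maps $L^{4/3}(\mathbb C)$ to $L^2$ of the layer with norm ${\rm O}(h^{1/2})$, and so $\|\mathcal Cg\|_{L^4}\lesssim h^{1/2}\|g\|_{L^2}$. The same argument applies to $\eta G\mathsf E$, using (a).

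For (b), take $G=\mathcal C\big(\overline{(u-Pu)}\,e^{-\varphi}\mathbf 1_\Omega\big)$, which is ${\rm O}(w^{-N-1})$ by orthogonality. By (a), (c) and Hölder's inequality on $D$, we have $\|e^\varphi G\|_{\Omega\cup D}\lesssim h\|u-Pu\|_\Omega$. Since $uG={\rm O}(w^{-2})$,
$$\|u-Pu\|_\Omega^2=\int u\,\bar\partial G=-\int G\,\bar\partial u\lesssim h\|u-Pu\|_\Omega\|\bar\partial u\|_{\mathbb C}.\qquad\square$$

On a disk $D$ of radius ${\rm O}(h)$ there is a *local gauge* $H$ for which $\varphi-2\operatorname{Re}H$ is bounded: subtract from $\varphi$ the logarithmic potential of the background in $D$. The sub-mean value inequality and (c) then give
$$|q|e^{-\varphi/2}\lesssim h^{-1}\|q\|_\Omega\qquad(q\in\mathcal P,\ d\lesssim h). \tag{3.5}$$

### 3.1 Case: $\zeta$ inside the container

**Proposition 3.2.** *For $\zeta\in\Omega$ with $d=d(\zeta)\ge h$,*
$$|J-J_0|\lesssim h^2+h^{-1}e^{-cd^2/h^2},\qquad|T-T_0|\lesssim h+h^{-2}e^{-cd^2/h^2}.$$

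*Proof of Proposition 3.2.* Normalise $\varphi(\zeta)=0$, and put $w=\zeta+h_\zeta y$ with $h_\zeta:=(Nb(\zeta))^{-1/2}$. There is a holomorphic $H$ on $|w-\zeta|<d$, with $H(\zeta)=0$, such that
$$\varphi^H:=\varphi-2\operatorname{Re}H=|y|^2+2\operatorname{Re}(c_1y^2\bar y+c_2y^3\bar y)+c_3|y|^4+{\rm O}(h^3|y|^5).$$
Here $c_1=h_\zeta\,\partial b/2b$ and $c_2=h_\zeta^2\,\partial^2b/6b$, evaluated at $\zeta$, and $c_3={\rm O}(h^2)$.

Put $a(y):=1+c_1y+(2c_2-c_1^2)y^2$ and $\varrho:=\min(d/h_\zeta,\log N)$. For $|y|\le\varrho$,
$$a\,e^{-\varphi^H}=e^{-|y|^2}\big(\Pi(y,\bar y)+{\rm O}(h^3(1+|y|)^{12})\big),$$
where the polynomial $\Pi$ collects the terms of order at most $h^2$. The monomials $y^i\bar y^j$ in $\Pi$ with $i>j$ are
$$c_1(y-y^2\bar y)+(2c_2-c_1^2)y^2-(c_1^2+c_2)y^3\bar y+\tfrac12c_1^2y^4\bar y^2 .$$
Using $\int|y|^{2k}e^{-|y|^2}dA=\pi k!$, we find that $\int\Pi\,y^{-1}\bar y^ke^{-|y|^2}dA=0$ for every $k\ge0$.

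Let $\eta$ be a radial cutoff, equal to $1$ for $|y|\le\varrho/2$ and supported in $|y|<\varrho$. Set $f:=\eta\,a\,e^H/(w-\zeta)$. For $q\in\mathcal P$, expand $qe^{-H}$ in powers of $y$. Only two of its coefficients pair with $\Pi/y$, and they contribute only Gaussian tails. Thus $|\langle f,q\rangle|\lesssim(h^3+e^{-c\varrho^2})\|q\|_\Omega$.

The function $u:=C-f$ has no pole, and $h\|\bar\partial u\|_{\mathbb C}\lesssim e^{-c\varrho^2}$. By (3.2) and Lemma 3.1(b), $\|u\|_\Omega\lesssim h^3+e^{-c\varrho^2}$. Therefore $e^{-H}R=a(y)+{\rm O}(h^3+e^{-c\varrho^2})$ on a fixed disk about $y=0$. Cauchy's estimates finish the proof, because
$$\frac{a'(0)}{h_\zeta}=\frac12\partial L=J_0,\qquad \frac{a''(0)}{h_\zeta^2}=\frac23\partial^2L+\frac16(\partial L)^2=T_0.\qquad\square$$

### 3.2 Case: $\zeta$ outside the container

**Proposition 3.3.** *For $\zeta$ in a bounded subset of $\mathbb C\setminus\overline\Omega$ with $d=d(\zeta)\ge h$,*
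$$|J-J_0|\lesssim d^{-1}(h/d)^{1/4},\qquad|T-T_0|\lesssim d^{-2}(h/d)^{1/4}. \tag{3.6}$$

By Proposition 3.2, the bounds (3.6) also hold inside $\Omega$.

*Proof of Proposition 3.3.* Let $U$ be the component containing $\zeta$, with $\infty$ added if it is unbounded. Let $\psi$ map $U$ conformally onto the unit disk with $\psi(\zeta)=0$. Let $S$ be holomorphic and zero-free on $U$ with $|S|^2=e^{L/2}$, so that $S'/S=J_0$.

To damp the singularities at the vertices, let $p_j^*\in\Omega$ lie on the bisector at distance $h$ from $p_j$, and put
$$m(w):=\prod_{p_j\in\partial U}\frac{w-p_j}{w-p_j^*}.$$
On $\overline U$ we have $|m|\lesssim\min(1,r/h)$, $|m-1|\lesssim\min(1,h/r)$ and $|m'|\lesssim h/(h+r)^2$. Define on $U$
$$f_0:=\frac{mS\sqrt{\psi'}}{\psi},\qquad G_0:=-\sqrt{\frac\pi{2N}}\;\frac{m\sqrt{\psi'}}{S}.$$
On $\partial U$ we have $|\psi|=1$, $n\psi'=|\psi'|\psi$ and $|S|^2=\sqrt b$. Hence
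$$-n\sqrt{2B/\pi}\;G_0=(m/\bar m)\,\overline{f_0}\qquad\text{on }\partial U. \tag{3.7}$$

Put $f:=\mathsf Ef_0$ and $G:=G_0/\mathsf E$ on $U$. For small $c$ the strips $w=z(s)+xn(s)$, $0\le x<c\,r(z(s))$, along the sides of $\partial U$ are disjoint and lie in $\Omega$. Let $\eta$ be a cutoff function of $x/r(z(s))$, equal to $1$ near $0$ and supported in the strips. There we set
$$f:=\eta\,\mathsf E\,e^{-Bx^2}f_0(z(s)),\qquad G:=\eta\,\mathsf E^{-1}g(\sqrt B\,x)\,G_0(z(s)),\qquad g(y):=e^{y^2}\operatorname{erfc}(\sqrt2\,y),$$
with $\mathsf E$ as in (3.4). Elsewhere we set $f=G=0$. Both functions are continuous across $\Gamma$. Apart from the pole of $f$ at $\zeta$, they have the regularity and growth required in Lemma 3.1.

The two profiles satisfy
$$(\tfrac12\partial_x+Bx)e^{-Bx^2}=0,\qquad(\tfrac12\partial_x-Bx)\,g(\sqrt Bx)=-\sqrt{2B/\pi}\,e^{-Bx^2}.$$
By (3.4) and (3.7), the leading terms therefore cancel in $\bar\partial f$ and in $f-e^\varphi\overline{\bar\partial G}$. What remains comes from the error in (3.4), from $m-\bar m$, from tangential derivatives and from $\nabla\eta$. Tangential derivatives are bounded by (A.3) and (A.4). The factor $|\nabla\eta|\lesssim1/r$ is compensated by $|m|\lesssim\min(1,r/h)$. We obtain
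$$\big(h|\bar\partial f|+|f-e^\varphi\overline{\bar\partial G}|\big)e^{-\varphi/2}\lesssim\Big(\min\Big(1,\frac hr\Big)+\frac hd\Big)|\psi'|^{1/2}e^{-cx^2/h^2},$$
where $r$ and $\psi'$ are evaluated at $z(s)$.

Now $|\psi'|ds/2\pi$ is harmonic measure seen from $\zeta$. By (A.4) it gives mass ${\rm O}((\varrho/d)^{1/2})$ to $\{r<\varrho\}$. Summing over dyadic $\varrho\geq h$, we get
$$h\|\bar\partial f\|_\Omega+\|f-e^\varphi\overline{\bar\partial G}\|_\Omega\lesssim h^{1/2}(h/d)^{1/4}.$$

The residue of $f$ at $\zeta$ is $\mathfrak r=(\mathsf EmS/\sqrt{\psi'})(\zeta)$. By the Schwarz lemma, $|\mathfrak r|\gtrsim d^{1/2}|\mathsf E(\zeta)|$. Since $\int q\,\bar\partial G=0$ for $q\in\mathcal P$, Lemma 3.1(b) applied to $u:=\mathfrak rC-f$ gives $M\lesssim h^{1/2}(h/d)^{1/4}$. By Lemma 3.1(c), $|u/\mathsf E|\lesssim d^{-1/2}(h/d)^{1/4}$ for $|w-\zeta|\le d/2$. On that disk $m(w)/m(\zeta)=1+{\rm O}(h/d)$, and so
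$$\frac{\mathsf E(\zeta)}{\mathsf E(w)}R(w,\zeta)=\frac{S(w)}{S(\zeta)}\cdot\frac{(w-\zeta)\sqrt{\psi'(w)\psi'(\zeta)}}{\psi(w)}+{\rm O}\big((h/d)^{1/4}\big).$$
The first two derivatives of the left side at $w=\zeta$ are $J$ and $T$. The second factor on the right is $1+\frac1{12}\{\psi,\zeta\}(w-\zeta)^2+\cdots$, and $\{\psi,\zeta\}=\{\phi,\zeta\}$. Cauchy's estimates give (3.6). $\square$

### 3.3 Case: $\zeta$ near the wall

**Proposition 3.4.** *(i) For each fixed $K$ and $d(\zeta)\le Kh$, we have $|J(\zeta)|\lesssim h^{-1}$ and $\int_{|z-\zeta|<h}|T|\,dA\lesssim1$.*

*(ii) For each $\theta\in\,]0,2\pi[$ there are functions $J^\theta,T^\theta$ on $\mathbb C$ with the following property. Let $p\in\Gamma$ have interior angle $\theta$, with $\theta=\pi$ on a side. Let $\ell\in\mathbb C$ point along the inner bisector at $p$, with $|\ell|=(Nb(p))^{-1/2}$. Then*
$$\ell J(p+\ell y)\to J^\theta(y)\ \text{ pointwise},\qquad\ell^2T(p+\ell y)\to T^\theta(y)\ \text{ in }L^1_{\rm loc}.$$
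*The functions $J^\pi$ and $T^\pi$ are real and depend only on $\operatorname{Re}y$.*

*Proof of Proposition 3.4.* Normalise $\varphi(\zeta)=0$. Let $D$ be the disk of radius $4h$ about $\zeta$, and let $H$ be a local gauge on $D$ with $H(\zeta)=0$. Put $f:=\eta e^H/(w-\zeta)$, where the cutoff $\eta$ equals $1$ within distance $h$ of $\zeta$ and $0$ beyond $2h$.

By (3.5), $|\langle f,q\rangle|\lesssim\|q\|_\Omega$ for $q\in\mathcal P$. Lemma 3.1(b) then shows that $u:=C-f$ has $M\lesssim1$. With Lemma 3.1(c), this bounds $e^{-H}R$ for $|w-\zeta|\le h/2$. In the local gauge, $\partial\varphi={\rm O}(h^{-1})$. Also $\partial^2\varphi$ is the Beurling transform of a function of size ${\rm O}(N)$, so its $L^1$ norm on $D$ is ${\rm O}(1)$. This proves (i).

For (ii) we also need the dual potential $G:=\mathcal C(\bar Ce^{-\varphi}\mathbf 1_\Omega)$, which is ${\rm O}(w^{-N-1})$ by (3.2). Put
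$$G_1:=\tilde\eta\,e^{-H}\,\mathcal C\big(e^H\bar fe^{-\varphi}\mathbf 1_\Omega\big),$$
where $\tilde\eta$ is supported in $D$ and equals $1$ within distance $3h$ of $\zeta$. Then $|G_1|e^{\varphi/2}\lesssim1+\log_+(h/|w-\zeta|)$, and Lemma 3.1 applies to $G-G_1$ with $M'\lesssim h$.

Now pass to the variable $y$, with $\zeta=p+\ell y_0$ and $y_0$ fixed. The container converges to the wedge $W=\{|\arg y|<\theta/2\}$. Fix any $\varphi_\infty$ with $\partial\bar\partial\varphi_\infty=\mathbf 1_W$. After changes of gauge on slowly growing disks, $\varphi\to\varphi_\infty$ in $W^{2,q}_{\rm loc}$ for all $q<\infty$.

The bounds just obtained are gauge invariant and of order one in the variable $y$. By Montel's theorem and Fatou's lemma, every subsequence has a further subsequence along which $R$ converges locally uniformly and $G$ converges in $L^1_{\rm loc}$. The limits have these properties:

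- $C-(y-y_0)^{-1}$ is entire, and $\bar\partial G=\bar Ce^{-\varphi_\infty}\mathbf 1_W$.
- Outside a compact set, $Ce^{-\varphi_\infty/2}$ and $Ge^{\varphi_\infty/2}$ belong to $L^2(W)$ and to $L^4(\mathbb C\setminus W)$.

These properties determine $C$. Let $(u,g)$ be the difference of two such pairs, and let $\eta_\varrho$ be a standard cutoff at radius $\varrho$. Since $u$ is entire,
$$\int_W\eta_\varrho|u|^2e^{-\varphi_\infty}dA=-\int ug\,\bar\partial\eta_\varrho\,dA .$$
Near infinity, $ug$ is integrable on $W$ and square integrable off $W$. Moreover $\|\nabla\eta_\varrho\|_{L^\infty}\to0$ and $\|\nabla\eta_\varrho\|_{L^2}$ is bounded. So the right side tends to $0$ as $\varrho\to\infty$, and $u=0$.

Hence the whole sequence converges, and (3.1) gives the asserted limits. The limiting problem is gauge covariant, so they depend only on $\theta$. For $\theta=\pi$ it is also covariant under translation along the wall and under $y\mapsto\bar y$. Uniqueness then gives the last assertion. $\square$

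## 4 Deformation of the container

An *admissible path* is a piecewise smooth family $(\Omega_t,b_t)$, $0\le t\le1$, of pairs as in §1.2, along which the length $\int\sqrt{b_t}\,ds$ of each side is constant. Once a wall has become smooth we forget its vertices, which then contribute nothing to (2.2).

**Lemma 4.1.** *Every pair $(\Omega,b)$ is joined by admissible paths to a pair with a smooth wall. If $\chi=1$, this pair can be the unit disk with any radial density giving the same total length. If $\chi<1$, we can arrange that one hole is the unit disk and that $b=c/|z|^2$ near it.*

*Proof of Lemma 4.1.* Near each vertex, write the sides as graphs over their tangents and flatten them with a cutoff. They are then radii of a small disk. Turn one of them, through an angle cut off in the radial variable, until $\theta_j=\pi$. The wall is now smooth, and an isotopy of the plane takes any one of its curves to the unit circle.

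It remains to choose $b_t$ between given end values. The length conditions are affine in $\sqrt{b_t}|_\Gamma$. Once the boundary values are fixed, the mass condition is affine in $b_t$. Both have positive solutions locally in $t$, and we glue these with a partition of unity in $t$. $\square$

**Lemma 4.2.** *Along an admissible path there is a compactly supported Lipschitz field $v=v_t$, smooth off the vertices, whose flow carries $\Omega_0,\mu_0$ to $\Omega_t,\mu_t$. Its strain $\nu:=\bar\partial v$ vanishes on the open sides, and $\operatorname{div}v$ is Lipschitz. Near a vertex, with the origin at $p_j$ and the inner bisector as positive axis,*
$$v=\dot p_j+(\sigma_j+i\omega_j)z+\dot\theta_jV^{\theta_j}(z)+v_1,\qquad|\nabla^kv_1|\lesssim r^{2-k}, \tag{4.1}$$
*with $\sigma_j,\omega_j$ real. The field $V^\theta$ depends only on $\theta$ and is homogeneous of degree one. Also $\bar\partial V^\theta$ vanishes in sectors about the rays $\arg z=\pm\theta/2$.*

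*Proof of Lemma 4.2.* Parametrise a side, slightly extended, by $z(s,t)$, where $s$ is arclength for the metric $\sqrt b\,|dz|$. Consider the chart
$$(s,x)\mapsto z(s,t)+y(s,x,t)\,n(s,t),$$
with $y$ determined by $y|_{x=0}=0$ and $b\,dA=ds\,dx$. For every $t$ this chart is conformal along $x=0$. Its velocity field therefore satisfies $\bar\partial v=0$ on the side, and $\partial_tb+\operatorname{div}(bv)=0$ near it.

At a vertex we have two such fields, $v_-$ for the incoming side and $v_+$ for the outgoing side. The side lengths are constant, so both equal $\dot p_j$ at the vertex. There they are conformal and have the same divergence, so $v_+-v_-=-i\dot\theta_jz+{\rm O}(r^2)$. As $b(v_+-v_-)$ is divergence-free, it equals $\nabla^\perp\Psi$ with $\Psi=-\frac12b(p_j)\dot\theta_jr^2+{\rm O}(r^3)$.

Choose once and for all a function $\eta^\theta(\arg z)$, smooth in $\theta$, equal to $0$ near the incoming ray and $1$ near the outgoing ray. Put
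$$v:=v_-+b^{-1}\nabla^\perp(\eta^{\theta_j}\Psi).$$
This gives (4.1) with $V^\theta=-\frac12\nabla^\perp(\eta^\theta r^2)$. The continuity equation now holds in a neighbourhood of $\Gamma$, and it shows that $\operatorname{div}v$ is Lipschitz.

Cut $v$ off away from $\Gamma$. The defect in the continuity equation on $\Omega$ is smooth and compactly supported, and has integral $\frac d{dt}\int_{\Omega_t}b_t=0$. Since $\Omega$ is connected, the defect is the divergence of a smooth field compactly supported in $\Omega$. Subtracting that field from $bv$ completes the construction. $\square$

Write $\partial v=\sigma+i\omega$, and let a dot denote the derivative following the flow. On the sides, $\sigma$ is the rate of stretching and $\omega$ is the rate at which the tangent turns. On $\overline\Omega$ we have $\dot L=-2\sigma$.

**Proposition 4.3.** *Along an admissible path,*
$$\frac d{dt}\Big(\log Z_N+\frac N2E[\mu]\Big)=-\frac1\pi\operatorname{Re}\int_{\mathbb C}\big(\nu T+2J\,\partial\nu\big)\,dA. \tag{4.2}$$

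*Proof of Proposition 4.3.* Put $\mathrm f:=\sum_k\delta_{z_k}-N\mu$. The integrand of (1.3), including the prefactor $e^{N^2I[\mu]}$, is $\exp\iint\log|z-w|\,d\mathrm f\,d\mathrm f$, with the diagonal omitted. Changing variables by the flow gives
$$\frac d{dt}\log Z_N=\operatorname{Re}\mathbb E\iint_{z\ne w}\frac{v(z)-v(w)}{z-w}\,d\mathrm f\,d\mathrm f+\mathbb E\sum_k2\sigma(z_k).$$
Since $v=\mathcal C\nu$, the difference quotient equals $-\pi^{-1}\int\nu(\zeta)(\zeta-z)^{-1}(\zeta-w)^{-1}dA(\zeta)$. By (3.1), the first term is therefore $-\pi^{-1}\operatorname{Re}\int\nu(T+\partial^2\varphi)\,dA$. Integration by parts gives $\pi^{-1}\operatorname{Re}\int\nu\,\partial^2\varphi\,dA=N\int\sigma\,d\mu$.

The mean of $\mathrm f$ has the real density $\pi^{-1}\bar\partial J$. Hence the second term is $2N\int\sigma\,d\mu-2\pi^{-1}\operatorname{Re}\int J\,\partial\nu\,dA$. Finally, $\frac d{dt}E[\mu]=-2\int\sigma\,d\mu$. $\square$

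**Proposition 4.4.** *There are a universal real constant $c_*$ and a universal locally Lipschitz function $\kappa$, with $\kappa(\pi)=0$, such that the quantity*
$$\log Z_N+\frac N2E[\mu]-\frac\Upsilon{48}\log N-F[\Omega,b]+\frac{c_*}{2\pi}\int_\Omega\Delta L\,dA-\sum_j\kappa(\theta_j) \tag{4.3}$$
*changes by ${\rm o}(1)$ between the ends of any admissible path.*

*Proof of Proposition 4.4.* Take $\delta=h$, and let $\mathbf 1_\delta$ be the indicator of the complement of the disks removed in the definition of $U_\delta$. Put $\hat T:=T-\mathbf 1_\delta T_0$ and $\hat J:=J-J_0$.

Split $\nu=\nu^{\rm c}+\nu^{\rm s}$, where $\nu^{\rm c}$ is the sum of the terms $\dot\theta_j\bar\partial V^{\theta_j}$, each cut off to a small fixed disk about $p_j$. By Lemma 4.2, $|\nu^{\rm s}|\lesssim d$ and $|\nabla\nu^{\rm s}|\lesssim1$. On the support of $\nu^{\rm c}$ we have $d\asymp r$, $|\nu^{\rm c}|\lesssim1$ and $|\nabla\nu^{\rm c}|\lesssim1/r$.

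The integral in (4.2) is $S^{\rm wall}+S^{\rm corner}+S^{\rm macro}$, where
$$\begin{aligned}S^{\rm wall}&:=\int\big(\nu^{\rm s}\hat T+2\hat J\,\partial\nu^{\rm s}\big)dA,\qquad S^{\rm corner}:=\int\big(\nu^{\rm c}\hat T+2\hat J\,\partial\nu^{\rm c}\big)dA,\\ S^{\rm macro}&:=\int\big(\mathbf 1_\delta\,\nu T_0+2J_0\,\partial\nu\big)dA.\end{aligned}$$
Below, each ${\rm o}(1)$ is bounded uniformly in $t$ and tends to zero for each $t$, so it may be integrated along the path. The symbols $k_1,k_2,k_3$ denote universal, locally bounded, measurable functions of the angle.

**Computation of $S^{\rm wall}$.** By (3.6), for large $K$ the region $d\ge Kh$ contributes
$${\rm O}\Big(\int_{Kh}^\infty x^{-1}(h/x)^{1/4}dx\Big)={\rm O}(K^{-1/4}).$$
In the layer $d\le Kh$, the terms with $T_0$ and $J_0$ tend to zero by (A.2) and (A.3). For the terms with $T$ and $J$, we average over boxes of length $h$ along the wall. Proposition 3.4(i) then permits dominated convergence in the arclength variable.

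At signed distance $x$ from a side, $\nu^{\rm s}=x\,\partial_n\nu+{\rm O}(x^2)$ and $2\partial\nu^{\rm s}=\bar n\,\partial_n\nu+{\rm O}(x)$. Apply Proposition 3.4(ii), and then let $K\to\infty$. The local scale $|\ell|$ cancels, and we get
$$S^{\rm wall}=c_*\oint\bar n^2\,\partial_n\nu\,ds+{\rm o}(1),\qquad c_*:=\int_{\mathbb R}\big(yT^\pi(y)+J^\pi(y)\big)dy\in\mathbb R .$$

On a side, $\bar n^2\partial_n\nu=2\bar n\,\bar\partial(\partial v)$, and its real part is $\partial_n\sigma+\partial_s\omega$. The integral of $\partial_s\omega$ over the open sides is $\sum_j\dot\theta_j$. Because the flow is conformal on the sides,
$$\frac d{dt}\int_\Omega\Delta L\,dA=-\frac d{dt}\oint\partial_nL\,ds=2\oint\partial_n\sigma\,ds .$$
Hence
$$-\frac1\pi\operatorname{Re}S^{\rm wall}=-\frac{c_*}{2\pi}\frac d{dt}\int_\Omega\Delta L\,dA-\frac{c_*}\pi\sum_j\dot\theta_j+{\rm o}(1). \tag{4.4}$$

**Computation of $S^{\rm corner}$.** Rescale about $p_j$ as in Proposition 3.4(ii). By (A.2) and (A.3), $\ell J_0\to0$, and $\ell^2\mathbf 1_\delta T_0$ tends to
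$$T_0^\theta(y):=\frac{1-\alpha^{-2}}{12y^2}\,\mathbf 1_{\{y\notin W,\ |y|>1\}},\qquad\alpha=2-\theta/\pi .$$
By (3.6), the rescaled integrand is ${\rm O}(|y|^{-9/4})$ at infinity, uniformly in $N$. On compact sets we use Proposition 3.4. Therefore
$$-\frac1\pi\operatorname{Re}S^{\rm corner}=\sum_jk_1(\theta_j)\dot\theta_j+{\rm o}(1), \tag{4.5}$$
where
$$k_1(\theta):=-\frac1\pi\operatorname{Re}\int\big[(T^\theta-T_0^\theta)\,\bar\partial V^\theta+2J^\theta\,\partial\bar\partial V^\theta\big]dA.$$

**Computation of $S^{\rm macro}$: the terms containing $L$.** Here the factor $\mathbf 1_\delta$ can be dropped, by (A.3). For $A=\Omega$ or $A=\mathbb C$,
$$\frac d{dt}\int_A|\partial L|^2=-2\operatorname{Re}\int_A\nu(\partial L)^2+\frac12\int_A\nabla L\cdot\nabla\dot L .$$
Outside $\Omega$ the function $L$ is harmonic, so there too we may replace $\dot L$ by $-2\sigma$. Now use the identity $\nabla L\cdot\nabla f\,dA=4\,\partial L\,\bar\partial f\,dA+i\,df\wedge dL$ with $f=\partial v$. This gives
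$$\frac d{dt}\int_A|\partial L|^2=-2\operatorname{Re}\int_A\big[\nu(\partial L)^2+2\,\partial\nu\,\partial L\big]+\oint_{\partial A}\omega\,dL. \tag{4.6}$$

Since $\nu=0$ on the sides, we may integrate by parts without boundary terms. Taking $A=\mathbb C$ in (4.6),
$$-\frac1\pi\operatorname{Re}\int\big[\nu(\partial J_0+J_0^2)+2J_0\,\partial\nu\big]=\frac1{8\pi}\frac d{dt}\int_{\mathbb C}|\partial L|^2. \tag{4.7}$$
The derivative of $d\Theta$ is $d\omega$, jumps included. So $-\oint\omega\,dL=\frac d{dt}\oint L\,d\Theta+2\oint\sigma\,d\Theta$, with $\sigma(p_j)=\sigma_j$. Taking $A=\Omega$ in (4.6),
$$-\frac1{6\pi}\operatorname{Re}\int_\Omega\nu\Sigma=-\frac1{24\pi}\frac d{dt}\Big(\int_\Omega|\partial L|^2+\oint L\,d\Theta\Big)-\frac1{12\pi}\oint\sigma\,d\Theta. \tag{4.8}$$

**Computation of $S^{\rm macro}$: the exterior Schwarzian.** Put $\Lambda:=\log\phi'$, $\lambda:=\operatorname{Re}\Lambda$ and $\tau:=\arg\phi$. Orient $\Gamma_\delta:=\partial U_\delta$ with $U_\delta$ on its right. It consists of truncated sides and small circular arcs. From $\dot\Lambda=\partial_t\Lambda+v\Lambda'$ we get $\bar\partial\dot\Lambda=\nu\Lambda'$, and so
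$$\nu\Sigma=\nu\big(\Lambda''-\tfrac12\Lambda'^2\big)=\partial(\nu\Lambda')-\bar\partial\big(\Lambda'\partial v+\tfrac12\dot\Lambda\Lambda'\big).$$
By Stokes' formula,
$$\int_{U_\delta}\nu\Sigma=\frac1{2i}\oint_{\Gamma_\delta}\Big(\Lambda'dv+\frac12\dot\Lambda\,d\Lambda\Big).$$

If $U_\delta$ moved with the flow, the derivative of $\mathcal A_\delta$ would be $2\operatorname{Re}\int\overline{\Lambda'}\,\partial\dot\Lambda=\operatorname{Im}\oint_{\Gamma_\delta}\dot\Lambda\,d\bar\Lambda$. In fact the radius $\delta/\sqrt{b(p_j)}$ has logarithmic derivative $\sigma_j$. By (4.1), the normal velocity of the flow relative to an arc is then that of $\dot\theta_jV^{\theta_j}$, up to ${\rm O}(\delta^2)$. By (A.2), the resulting correction is a function of $\theta_j$ times $\dot\theta_j$, up to ${\rm o}(1)$. Adding the two boundary integrals,
$$\operatorname{Re}\int_{U_\delta}\nu\Sigma+\frac14\dot{\mathcal A}_\delta=\frac12\oint_{\Gamma_\delta}\big[\operatorname{Im}(\Lambda'dv)+\operatorname{Im}\dot\Lambda\;d\lambda\big]+\sum_jk_2(\theta_j)\dot\theta_j+{\rm o}(1). \tag{4.9}$$

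On the arc about $p_j$, the integral of $\operatorname{Im}\dot\Lambda\,d\lambda$ is ${\rm o}(1)$, by (A.2) and (A.5). By (4.1), the integral of $\operatorname{Im}(\Lambda'dv)$ is
$$\sigma_j(\alpha_j^{-1}-1)\pi\alpha_j=-\sigma_j(\pi-\theta_j),$$
plus a function of $\theta_j$ times $\dot\theta_j$, plus ${\rm o}(1)$.

On the sides, $\Lambda'dv=(\sigma+i\omega)\,d\Lambda$, $d\operatorname{Im}\Lambda=d\tau-d\Theta$ and $\operatorname{Im}\dot\Lambda=\dot\tau-\omega$. So the integrand in (4.9) is $\sigma\,d\tau+\dot\tau\,d\lambda-\sigma\,d\Theta$.

Let $\mathcal B_\delta$ be $\mathcal B$ with the integral restricted to the truncated sides. Since $\lambda=\log|d\tau/ds|$, we have $\dot\lambda\,d\tau=d\dot\tau-\sigma\,d\tau$. Integrating by parts,
$$2\pi\dot{\mathcal B}_\delta=-\int(\sigma\,d\tau+\dot\tau\,d\lambda)+{\rm o}(1).$$
The end terms $\dot\tau(1+\lambda)$ cancel in pairs up to ${\rm o}(1)$. Indeed $\dot\tau$ is Hölder continuous by (A.5), while by (A.2) the values of $\lambda$ at the two ends of an arc are ${\rm O}(|\log\delta|)$ and differ by ${\rm o}(1)$. Thus (4.9) becomes
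$$-\frac1{6\pi}\operatorname{Re}\int_{U_\delta}\nu\Sigma=\frac{\dot{\mathcal A}_\delta}{24\pi}+\frac{\dot{\mathcal B}_\delta}6+\frac1{12\pi}\oint\sigma\,d\Theta+\sum_jk_3(\theta_j)\dot\theta_j+{\rm o}(1). \tag{4.10}$$

**Combining the terms.** Add (4.4), (4.5), (4.7), (4.8) and (4.10). The terms $\oint\sigma\,d\Theta$ cancel. Integrate over $t$, and put
$$\kappa(\theta):=\int_\pi^\theta\Big(k_1(\theta')+k_3(\theta')-\frac{c_*}{\pi}\Big)d\theta' .$$
At both ends of the path, $\mathcal B_\delta\to\mathcal B$, and since $\delta=N^{-1/2}$,
$$\frac{\mathcal A_\delta}{24\pi}=\frac\Upsilon{48}\log N+\frac{\mathcal A}{24\pi}+{\rm o}(1).$$
This is the assertion. $\square$

## 5 Proof of Theorem 2.1: simply connected case

For the unit disk with a radial density we have $\mathcal A=\mathcal B=\Upsilon=0$, and
$$F[\Omega,b]=-\frac{L(1)}{12}+\frac1{24}\int_0^1L'(\varrho)^2\varrho\,d\varrho,\qquad\int_\Omega\Delta L\,dA=2\pi L'(1).$$
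In this case (2.2) is therefore the known expansion (A.1).

Two radial densities with the same value $b(1)$ are joined by an admissible path, namely linear interpolation. Choosing them with different values of $L'(1)$, and comparing (A.1) with Proposition 4.4, we find
$$c_*=\tfrac1{16}-\beta^{\rm in}.$$

The quantities $\chi$ and $\oint\sqrt b\,ds$ are constant along admissible paths. With this value of $c_*$, Proposition 4.4 thus says that the validity of (2.2) is preserved along such paths, for containers of any connectivity. By Lemma 4.1, this proves the theorem for $\chi=1$. $\square$

## 6 Proof of Theorem 2.1: multiply connected case

We remove the holes one at a time. Suppose that the unit disk is a hole of $\Omega$. Suppose also that the annulus $1<|z|\le\varrho_3$ lies in $\Omega$ and that $b$ is radial there. Fix $1<\varrho_1<\varrho_2<\varrho_3$. Let $\Omega'$ be $\Omega$ with this hole filled. Let $b'$ be a normalised smooth positive density on $\Omega'$, radial on $\mathbb B:=\{|z|<\varrho_3\}$ and equal to $b$ for $|z|\ge\varrho_1$.

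**Proposition 6.1.** *Up to ${\rm o}(1)$, the difference $\log Z_N(\Omega,b)-\log Z_N(\Omega',b')$ depends only on the restrictions of $b$ and $b'$ to $\mathbb B$.*

*Proof of Proposition 6.1.* By Newton's theorem, $Q'-Q$ is radial and supported in $|z|\le\varrho_1$. Hence $I[\mu']-I[\mu]=\frac12\int(Q'-Q)\,d(\mu+\mu')$ has the stated property. By Andréief's identity, the rest of (1.3) is the Gram determinant of $1,z,\dots,z^{N-1}$.

On $\mathbb B$ write $\varphi=\psi+2\operatorname{Re}H$ and $\varphi'=\psi'+2\operatorname{Re}H$. Here $\psi$ and $\psi'$ are the radial potentials of the parts of the two backgrounds lying in $\mathbb B$, and $H$ is holomorphic. Let $u_k:=\int_{\Omega\cap\mathbb B}|z|^{2k}e^{-\psi}dA$, and define $u_k'$ likewise. If $qe^{-H}=\sum_k c_kz^k$, then $\|q\|^2_{\Omega\cap\mathbb B}=\sum_k|c_k|^2u_k$.

Let $k_0$ be the integer part of $N\mu(\{|z|<\varrho_2\})$. The function $2k\log|z|-\psi$ is concave in $\log|z|$, and for $k=k_0$ its maximum lies at $|z|=\varrho_2+{\rm O}(1/N)$. Consequently $u_k/u_k'=1+{\rm O}(e^{-cN})$ uniformly for $k\ge k_0$. The two squared norms therefore agree up to this factor on the subspace $\mathcal Q\subset\mathcal P$ of polynomials divisible by $z^{k_0}$.

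On $\mathcal P/\mathcal Q$ the squared quotient norm is at least $\sum_{k<k_0}|c_k|^2u_k$. For the reverse bound, take $u=\eta e^H\sum_{k<k_0}c_kz^k$, where the radial cutoff $\eta$ drops from $1$ to $0$ near $|z|=\varrho_3$. Then $\|\bar\partial u\|_{\mathbb C}\lesssim e^{-cN}\|u\|_\Omega$. Lemma 3.1(b), applied to $u-Pu$, gives $\|u-Pu\|_\Omega\lesssim e^{-cN}\|u\|_\Omega$. So the map sending $(c_k)_{k<k_0}$ to the corresponding coefficients of $Pu$ is exponentially close to the identity, in the norm $(\sum_{k<k_0}|c_k|^2u_k)^{1/2}$. The squared quotient norm is therefore $(1+{\rm O}(e^{-cN}))\sum_{k<k_0}|c_k|^2u_k$. The same holds for $\Omega'$.

Each Gram determinant is the product of those of $\mathcal Q$ and $\mathcal P/\mathcal Q$, and the dimensions are at most $N$. The ratio of the two determinants is thus $(1+{\rm o}(1))\prod_{k<k_0}u_k/u'_k$. $\square$

The change in the right side of (2.2) on filling the hole also depends only on $b$ and $b'$ in $\mathbb B$. We argue by induction on the number of holes. By Lemma 4.1 and Section 5, we may assume that $b=c/|z|^2$ on $\Omega\cap\mathbb B$.

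Compare $\Omega$ with the annulus $1<|z|<e^X$ carrying the density $c/|z|^2$, where $2cX=1$, and fill its hole with the same $b'$. The expansion (2.2) holds for $\Omega'$ by induction, and for the filled annulus by Section 5. By Proposition 6.1, it remains only to check (2.2) for this annulus.

There $Q=2c\log^2|z|+X$ and $I[\mu]=2X/3$. The monomials are orthogonal, with
$$\|z^k\|_\Omega^2=e^{-NX+X(k+1)^2/N}\sqrt{\frac{2\pi^3}{Nc}}\Big(1-\frac12\operatorname{erfc}\frac{k+1}{\sqrt{2Nc}}-\frac12\operatorname{erfc}\frac{N-1-k}{\sqrt{2Nc}}\Big).$$
Sum the logarithms over $0\le k<N$ by the trapezoidal rule. The endpoint corrections from the two walls cancel, and
$$\log Z_N=\frac N2\log\frac{2\pi^3}{Nc}+\frac{NX}2-4\gamma^{\rm in}\sqrt{Nc}+\frac X6+{\rm o}(1).$$

On the other hand, for this annulus $\chi=\Upsilon=\mathcal A=0$ and $\Delta L=0$. Moreover
$$E[\mu]=\log c-X,\qquad\oint\sqrt b\,ds=4\pi\sqrt c,\qquad\mathcal B=-X,\qquad\int_{\mathbb C}|\partial L|^2dA=2\pi X,\qquad\oint L\,d\Theta=-4\pi X.$$
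Hence $F=-\frac X6+\frac X{12}+\frac X4=\frac X6$, in agreement with (2.2). This completes the proof of Theorem 2.1. $\square$

## A Appendix

We record the results quoted above.

**The radial expansion.** For the unit disk and radial $b$, the case $r_1=1$ of [1, Theorems 2.1 and 2.2], which builds on [6], reads as follows in our normalisation (we have also used [1, Eq. for $\beta^{\rm in}$ in §2.4] to eliminate the constant $\alpha^{\rm in}=\log2-2\beta^{\rm in}$):
$$\begin{aligned}\log Z_N={}&-\frac12N\log N+\frac N2\big(\log(2\pi^3)-E[\mu]\big)-2\gamma^{\rm in}\sqrt{Nb(1)}-\frac1{12}\log N+\zeta'(-1)+2\beta^{\rm in}-\frac{\log2}2\\&-\frac{L(1)}{12}+\Big(\beta^{\rm in}-\frac1{16}\Big)L'(1)+\frac1{24}\int_0^1L'(\varrho)^2\varrho\,d\varrho+{\rm o}(1).\end{aligned} \tag{A.1}$$

**Conformal maps near corners.** The following estimates are classical [19, Ch. 3], [20, Ch. II, III]. They hold with some exponent $a>0$, uniformly along a path.

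The map $(z-p_j)^{1/\alpha_j}$ opens a corner into a $C^{1,a}$ curve. Kellogg's theorem then gives
$$\log\phi'=(\alpha_j^{-1}-1)\log(z-p_j)+{\rm const}+{\rm O}(r^a). \tag{A.2}$$
By Schauder estimates at scale $r$, the $k$-th derivatives of the remainder are ${\rm O}(r^{a-k})$.

In the variable $\phi$, the boundary values of $L$ are Hölder continuous. Hence $L$ and its harmonic conjugate are bounded outside $\Omega$, and
$$|\nabla^kL|\lesssim r^{a-k}\qquad(k\ge1). \tag{A.3}$$

For the map $\psi$ of §3.2, with $d=d(\zeta)$, we have on the sides
$$|\psi'|+\Big|\frac{\psi''}{\psi'}\Big|\lesssim\frac1{\min(r,d)},\qquad\int_{\{r<\varrho\}}|\psi'|\,ds\lesssim\Big(\frac\varrho d\Big)^{1/2}. \tag{A.4}$$
The first bound follows from the boundary Harnack and Schauder estimates for the Green function $-\log|\psi|$ at scale $\min(r,d)$. The second is Beurling's estimate.

Finally, conjugating the flow of $v$ by the maps $\phi_t$ gives quasiconformal self-maps of the disk, or of its exterior. By Ahlfors and Bers [21], these are differentiable in $t$. Their velocity field $\xi$ is tangent to the circle and satisfies $|\bar\partial\xi|=|\nu|\circ\phi^{-1}$. By reflection, $\xi\in W^{1,q}_{\rm loc}$ up to the circle, for every $q<\infty$. We have $\dot\tau=\operatorname{Im}(\xi(\phi)/\phi)$ and $\dot\Lambda=(\partial\xi)\circ\phi-\partial v$. Schauder estimates at scale $r$ show that these are smooth up to the open sides, and that
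$$\dot\tau\ \text{is Hölder continuous on }\Gamma,\qquad\dot\Lambda={\rm O}(r^{-\epsilon})\ \text{ for every }\epsilon>0. \tag{A.5}$$
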